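\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{SL}{Shrinking Law}
\newtheorem*{PT}{Puzzle Theorem}
\newtheorem*{MS}{Minimal Set Theorem}
\newtheorem*{YT}{Shrinking Law for rational maps}
\newtheorem*{WC}{Wandering Continuum Theorem}
\newtheorem*{CB}{Complexity Bound}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\VV}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\partial}
\newcommand{\sm}{\smallsetminus}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The Shrinking Law]{The Shrinking Law in Holomorphic Dynamics:\\ Yoccoz theory without puzzles}
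\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be holomorphic near a compact invariant set $\La$, which may contain recurrent critical points of any orders. We prove that pullbacks of small disks along $\La$ shrink, unless $\La$ contains a solenoid or a periodic continuum other than a repelling point. No puzzle is assumed: we deduce a necessary and sufficient condition for a puzzle to exist. It follows that every minimal set is a cycle of continua, a solenoid, or a Cantor set with a puzzle. We also obtain a Branner--Hubbard theorem for arbitrary holomorphic maps and a local connectivity theorem for rational maps of any degree.
\end{abstract}

\maketitle

\section{Introduction}

Local connectivity of Julia sets usually comes from one geometric fact: pullbacks of small disks shrink. For strongly recurrent critical points, the general method of proving this uses a {\it Yoccoz puzzle}, a nested system of disks mapped properly onto one another. For polynomials, a puzzle is cut out by rays and equipotentials. Its pieces were shown to shrink by Branner--Hubbard and Yoccoz for one simple critical point \cite{BH,H}. The Quasi-Additivity Law and the Covering Lemma of Kahn and Lyubich \cite{KL1} extended this to all degrees \cite{KL2,KS,QY}; see \cite{GP} for parabolic cycles. For rational maps, puzzles have been built family by family \cite{R,AY,QWY,DS}. A locally defined map offers nothing to build them from.

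In this paper we reverse the order. We prove shrinking directly, for an arbitrary holomorphic map, and get the puzzle as a consequence. Let us give the precise statements.

Throughout, $f\colon\Omega\to\C$ is holomorphic on an open set $\Omega\subset\C$ and is non-constant on each component. A non-empty compact set $\La\subset\Omega$ is {\it invariant} if $f(\La)\subset\La$. For $x\in\La$, the component of $f^{-n}(B(f^nx,r))$ containing $x$ is called a {\it pullback of order $n$} of the disk $B(f^nx,r)$. We say that {\it pullbacks shrink along $\La$} if, for some $r>0$, their diameters tend to $0$ as $n\to\infty$, uniformly in $x$. A continuum may be a single point. It is {\it periodic} if some iterate maps it onto itself.

A compact set $S=f(S)$ is called {\it cyclic} if, for every neighborhood $\OO$ of $S$ and every $M\geq1$, it can be covered by disjoint domains $W_i$, $i\in\Z/q\Z$ (for some $q\geq 1$), such that
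\begin{equation}\label{cyclic}
f(S\cap W_i)\subset W_{i+1},\qquad f^k(W_i)\subset\OO\quad\text{for } 0\leq k\leq Mq .
\end{equation}
Then every clopen partition of $S$ is refined by one that $f$ permutes cyclically. So a cyclic set with finitely many components is a {\it cycle of continua}. A cyclic set with infinitely many components will be called a {\it solenoid}. The map acts on the components of a solenoid as an adding machine; this is the topological pattern of infinite renormalization.

\begin{SL}
Let $\La$ be a compact invariant set that contains no solenoids, and no periodic continua other than repelling periodic points. Then pullbacks shrink along $\La$.
\end{SL}

Nothing is assumed about the critical points in $\La$, or about the behavior of $f$ away from $\La$.

A {\it puzzle} for $\La$ is a sequence $\VV_0\supset\VV_1\supset\dots\supset\La$ with the following properties. Each $\VV_n$ is a finite union of disjoint open topological disks meeting $\La$; the map $f$ takes each component of $\VV_{n+1}$ properly onto a component of $\VV_n$; and the diameters of the components tend to $0$. For large $k$ we then have $\VV_k\Subset\VV_0$, so $f^k\colon\VV_k\to\VV_0$ is a generalized polynomial-like map, the basic object of the rigidity theory in \cite{KS,CDKS}.

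\begin{PT}
A compact invariant set has a puzzle if and only if it is totally disconnected, all its cycles are repelling, and it contains no solenoids.
\end{PT}

For minimal sets, total disconnectedness is part of the conclusion:

\begin{MS}
Every minimal set is a cycle of continua, a solenoid, or a Cantor set with a puzzle.
\end{MS}

For a rational map, only the recurrent critical orbits have to be inspected:

\begin{YT}
Let $f$ be a rational map of degree at least $2$ without indifferent cycles. Let $\La$ be the union of the limit sets of the recurrent critical points in its Julia set $J$. Assume that $\La$ contains no solenoids and no non-degenerate periodic continua. Then pullbacks shrink along $J$. If $J$ is connected, it is locally connected.
\end{YT}

For instance, this applies whenever $\La$ is a Cantor set containing no adding machine.

For a continuum $L$, let $\omega(L)$ be the set of accumulation points of the sequence $f^j(L)$. The next result carries the Branner--Hubbard Conjecture, proved for polynomials in \cite{KS,QY}, over to all holomorphic maps.

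\begin{WC}
Let $L$ be a non-degenerate continuum whose orbit is relatively compact in $\Omega$. If $\omega(L)$ does not separate the plane, then it is a cycle of continua or a solenoid.
\end{WC}

\noindent{\bf A simple example.}
Let $f$ be holomorphic near two disjoint closed Jordan disks, and let $L$ be a continuum whose orbit stays in them. If the order of visits is not eventually periodic (say, it is the Fibonacci sequence), then $L$ is a point; see Corollary \ref{euclid}. It does not matter how the disks are mapped, or how many critical points they contain. The stable segments of a Smale horseshoe show that this is false for smooth maps.

\medskip
The two kinds of exceptions are real. Pullbacks do not shrink along the boundary of a rotation domain, and there are infinitely renormalizable quadratic Julia sets that are not locally connected \cite{Mi}. We do not decide which cycles of continua and which solenoids actually obstruct shrinking. In particular, our results say nothing about MLC, or about a critical orbit that is dense in a connected Julia set.

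Our analytic tool is hyperbolic area, which Ye \cite{Y} introduced to reprove the absence of wandering domains. Prochorov, Rempe and Waterman \cite{PRW} and Drach, Pardo-Sim\'on and U\v{c}akar \cite{DPU} bounded the area defect of a locally defined map and excluded wandering domains with bounded orbits. Lemma \ref{defect} is a version of their estimate with many target domains at once. By the same method, Drach \cite{D} reproved the Covering Lemma, and Lim \cite{L} showed that wandering continua of finite type entire maps have zero area. The scheme of our main recursion, in which a degenerate object is pushed down several levels and spread into many disjoint copies, is that of \cite{KL2}. What is new here is that the scheme works for pieces that are not mapped properly, and that a Morse--Hedlund count \cite{MH} replaces the combinatorics of tableaux and enhanced nests.

The main estimate is proved in \S\ref{sec bound}, the Shrinking Law in \S\ref{sec law}, and its consequences in \S\ref{sec appl}. The Appendix collects the background.

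\section{The Complexity Bound}\label{sec bound}

\subsection{Outline of the proof}
We take any neighborhood $D$ of the invariant set. The components of the set of points that stay in $D$ for $n$ steps play the role of puzzle pieces. We measure a continuum $L$ in a piece by the hyperbolic area of its neighborhood of fixed radius.

Along a chain of disjoint pieces, however long, this size changes by a bounded factor at most in the backward direction (\S\S\ref{sec defect}--\ref{sec chains}). If the orbit of $L$ visits at least $\kappa n$ pieces of depth $n$, then a bounded number of such chains suffices to quadruple the depth (\S\ref{sec long}). This gives a thin neighborhood of $L$ with many almost disjoint images. Such a set has small area (\S\ref{sec images}), and a quadratic inequality (\S\ref{sec quad}) turns this into a bound on the size of $L$.

\subsection{Pieces and admissible continua}\label{sec pieces}
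We write $\rho_U$ for the hyperbolic density of an open set $U$, taken componentwise. The symbols $\area_U$, $\diam_U$ and $B_U$ refer to this metric.

Fix an open set $D\Subset\Omega$. Let $D_0=D$ and $D_{n+1}=D\cap f^{-1}(D_n)$. The components of $D_n$ are called {\it pieces of depth $n$}. If two pieces intersect, the deeper one lies in the other. A piece $U$ of depth $n+1$ is mapped into a piece $V$ of depth $n$, and $U$ is a component of $D\cap f^{-1}(V)$. The map $U\to V$ need not be proper or onto.

Fix a compact set $K_0\subset D$ and $\eta\in(0,1]$. The set $K_\infty$ of points whose orbits stay in $K_0$ is a compact subset of every $D_n$, so it meets finitely many pieces of each depth. For a continuum $L\subset K_\infty$, put $L_j=f^j(L)$, and let $U_n(j)$ be the piece of depth $n$ containing $L_j$. A piece is {\it recurrent} if it contains $L_j$ for infinitely many $j$, or equivalently, if it meets $\omega(L)$. The {\it complexity} $p_L(n)$ is the number of recurrent pieces of depth $n$. It is non-decreasing in $n$. All points and all forward images of $L$ have the same complexity as $L$.

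For a piece $U\supset L$, let $N_U(L)$ be the open $\eta$-neighborhood of $L$ in the hyperbolic metric of $U$. Let $N^+_U(L)$ be the fill (see the Appendix) of the $4\eta$-neighborhood. We call $L\subset K_\infty$ {\it admissible} if $N_D^+(L_j)\subset D$ for all $j\geq0$. There are two sources of admissible continua:
\begin{itemize}
\item[(a)] If the components of $D$ are simply connected, every continuum in $K_\infty$ is admissible.
\item[(b)] For any $D$ and $K_0$ there are $\eta,\delta_0>0$ such that every continuum $L\subset K_\infty$ with $\sup_j\diam L_j\leq\delta_0$ is admissible. Indeed, the $4\eta$-neighborhood of $L_j$ then lies in a round disk contained in $D$.
\end{itemize}

\begin{CB}
For every $\kappa\in(0,1)$ there is $C=C(f,D,K_0,\eta,\kappa)$ with the following property. If $L$ is admissible and $p_L(k)\geq\kappa k$ for all $k\leq4n$, then $\diam_{U_n(0)}L\leq C$.
\end{CB}

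Until the end of the proof, $L$ is admissible, and $C,c$ denote positive constants depending only on $f,D,K_0,\eta,\kappa$. We let $K$ be the closed hyperbolic $\eta$-neighborhood of $K_0$ in $D$. It is compact, and it contains $N_U(L_j)$ for every piece $U\supset L_j$.

\begin{lem}\label{fill}
Let $U=U_{n+1}(j)$ and $V=U_n(j+1)$. Then
$$f(N_U(L_j))\subset N_V(L_{j+1}),\qquad f(N^+_U(L_j))\subset N^+_V(L_{j+1}).$$
Moreover, $N_U^+(L_j)\subset U$ for every piece $U\supset L_j$.
\end{lem}

\begin{proof}
By the Schwarz Lemma, $f\colon U\to V$ does not increase distances, and $N_U^+(L_j)\subset N_D^+(L_j)\subset D$. So $f$ is defined on this fill and maps it into the fill of the image. Induction on the depth shows that $N^+_{U_n(j)}(L_j)\subset D_n$. Being connected, this set lies in $U_n(j)$.
\end{proof}

In particular, for $z\in L_j$ every loop in $B_U(z,4\eta)$ is contractible in $U$. Hence the universal covering of $U$ is injective on the corresponding disk of radius $4\eta$. The Koebe Theorem gives
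\begin{equation}\label{koebe}
\rho_U(w)\asymp\frac1{\dist(z,\di U)},\qquad |w-z|\leq C\dist(z,\di U),\qquad w\in B_U(z,2\eta).
\end{equation}
We define the {\it size} of $L_j$ in $U$ as
$$A_U(L_j)=\area_U N_U(L_j)\geq c .$$
A {\it net} is a maximal subset of $L_j$ that is $\eta$-separated in $U$. The disks of radius $\eta/2$ about its points are disjoint, so it has at most $CA_U(L_j)$ points. The disks of radius $\eta$ cover $L_j$, and those of radius $2\eta$ cover $N_U(L_j)$. Since $L_j$ is connected,
\begin{equation}\label{diam}
\diam_UL_j\leq CA_U(L_j).
\end{equation}

\subsection{The area defect}\label{sec defect}
Fix two points $\alpha,\beta\notin D$. We write $f^*\rho_V^2=(\rho_V\circ f)^2|f'|^2$.

\begin{lem}\label{defect}
There is $C_0=C_0(f,D,K)$ with the following property. Let $V_1,\dots,V_l$ be domains in $\C\sm\{\alpha,\beta\}$, and let $U_i$ be a component of $D\cap f^{-1}(V_i)$. If the $U_i$ are pairwise disjoint, then
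$$\sum_i\int_{U_i\cap K}\bigl(\rho_{U_i}^2-f^*\rho_{V_i}^2\bigr)\leq C_0 .$$
The integrands are non-negative.
\end{lem}

\begin{proof}
Away from the critical points of $f$, define $u$ on $D$ by
$$u=\tfrac12\log\bigl(\rho^2_{U_i}/f^*\rho^2_{V_i}\bigr)\ \text{ on } U_i,\qquad u=0\ \text{ elsewhere}.$$
By the Schwarz Lemma, $u\geq0$. On $U_i$ we have $\Delta u=\rho_{U_i}^2-f^*\rho_{V_i}^2\geq0$.

For $z$ in a compact subset of $D$, the inverse branch $g$ with $g(f(z))=z$ is defined on the disk $B_z=B(f(z),c|f'(z)|^2)$ and takes values in $D$. Here and below the constants depend on the compact set. For $z\in U_i$, let $h(z)\in(0,\infty]$ be the distance in $V_i$ from $f(z)$ to $V_i\sm B_z$. The universal covering of $V_i$ centered at $f(z)$ maps $\{|t|<\tanh(h(z)/2)\}$ into $V_i\cap B_z$. Composing with $g$, we get a map of this disk into $U_i$. The Schwarz Lemma gives
\begin{equation}\label{coth}
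u(z)\leq\log\coth(h(z)/2).
\end{equation}

Let $\zeta\in D\cap\di U_i$ be non-critical. Then $f(\zeta)\notin V_i$. Comparing $V_i$ with the plane punctured at $f(\zeta),\alpha,\beta$, we see that $h(z)\to\infty$ as $z\to\zeta$. So $u(z)\to0$. Thus $u$ is continuous and subharmonic in $D$ away from the critical points.

Comparing $V_i$ with $\C\sm\{\alpha,\beta\}$ gives $h(z)\geq c|f'(z)|^2$. By (\ref{coth}), the function $v=u+2\log|f'|$ satisfies
$$2\log|f'|\leq v\leq C$$
on compact subsets of $D$. So $v$ extends subharmonically across the critical points. Let $\chi\geq0$ be a smooth function with compact support in $D$ and equal to $1$ on $K$. The sum in question is at most
$$\int\chi\,\Delta v=\int v\,\Delta\chi ,$$
and the last integral is bounded independently of the domains.
\end{proof}

\subsection{Chains and a transformation rule}\label{sec chains}
A {\it chain} of length $t$ is a sequence of pieces
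$$U^i=U_{n+t-i}(j+i),\qquad 0\leq i\leq t .$$
It is determined by $U^0$, its depth, and $t$. It has {\it rank at most $s$} if its terms can be divided into $s$ families, each consisting of pairwise disjoint pieces. In this case every point lies in at most $s$ terms.

\begin{lem}\label{transform}
Consider a chain of rank at most $s$.
\begin{itemize}
\item[(i)] The map $f^t$ is at most $d(s)$-to-one on $N_{U^0}(L_j)$, where $d(s)$ depends only on $f,D,s$.
\item[(ii)] If $f^t$ is at most $d$-to-one on an open set $E\subset N_{U^0}(L_j)$, then
$$\area_{U^0}E\leq d\,\bigl(\area_{U^t}f^t(E)+sC_0\bigr).$$
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\Sigma$ and $d_0$ be as in Lemma \ref{valence}. By Lemma \ref{fill}, the simply connected domains $N^+_{U^i}(L_{j+i})\subset U^i$ are mapped each into the next. At most $s|\Sigma|$ of them meet $\Sigma$. So all but at most $s|\Sigma|$ of these maps are injective, and we can take $d(s)=d_0^{s|\Sigma|}$.

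(ii) Integrate the identity
$$\rho_{U^0}^2=(f^t)^*\rho_{U^t}^2+\sum_{i<t}(f^i)^*\bigl(\rho_{U^i}^2-f^*\rho_{U^{i+1}}^2\bigr)$$
over $E$. Each $f^i$ is at most $d$-to-one on $E$ and maps it into $U^i\cap K$. Now apply Lemma \ref{defect} to each of the $s$ families.
\end{proof}

It is important that $d$ in (ii) may be much smaller than $d(s)$.

\subsection{Sets with many disjoint images}\label{sec images}

\begin{lem}\label{images}
Let $V=U_n(j)$, and let $E\subset N_V(L_j)$ be open. Suppose that for $0\leq i<T$ the maps $f^i$ are at most $d$-to-one on $E$, the sets $f^i(E)$ lie in $K$, and no point belongs to more than $s$ of these sets. Then
$$\area_VE\leq C\,d\,s\left(\frac{n+1}{T}\,A_V(L_j)+1\right).$$
\end{lem}

\begin{proof}
Take a net in $L_j\subset V$. For a point $z$ of the net, let $a\in\di V$ be a nearest boundary point, and put $\delta=|z-a|$. Choose $R>1$ with $\pi^2/\log R<\eta$. The annulus $\{\delta/R<|w-a|<R\delta\}$ contains a point $b\in\di V$. Otherwise it would lie in $V$, and its core circle would be a loop through $z$ of hyperbolic length less than $\eta$. This would give $a\in N_V^+(L_j)\subset V$.

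By (\ref{koebe}), on $B_V(z,2\eta)$ we have
\begin{equation}\label{two points}
\rho_V\leq C/\delta\leq C\rho_{\C\sm\{a,b\}} .
\end{equation}

The points $a,b$ do not belong to $D_n$, so their orbits leave $D$ within $n$ steps. Let $Q$ consist of $\alpha$, $\beta$, and all these orbits (for all $z$), each taken up to its first point outside $D$. Then
$$|Q|\leq C(n+1)A_V(L_j),\qquad f(Q\cap D)\subset Q .$$
Let $X=\C\sm Q$ and $X'=D\cap f^{-1}(X)\subset X$. By (\ref{two points}), $\area_VE\leq C\area_XE$.

Put $\nu=\rho_{X'}^2-f^*\rho_X^2\geq0$. Lemma \ref{defect}, applied to the components of $X'$ that meet $K$, gives $\int_K\nu\leq C_0$. Since $X'\subset X$, we have $\rho_X^2\leq f^*\rho_X^2+\nu$ on $X'$. Iterating this inequality, we obtain for $i<T$:
$$\area_XE\leq d\area_Xf^i(E)+d\sum_{l<i}\int_{f^l(E)}\nu\leq d\area_Xf^i(E)+dsC_0 .$$
Finally, $\sum_{i<T}\area_Xf^i(E)\leq s\area_X X\leq2\pi s|Q|$. Averaging over $i$ completes the proof.
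\end{proof}

\subsection{A quadratic inequality}\label{sec quad}
The following estimate takes the place of the inequality $Y^2\leq2XZ$ of \cite{KL1}.

\begin{lem}\label{quadratic}
Let $U\subset V$ be pieces containing $L_j$, and let $E=N_U(L_j)$. Then
$$A_V(L_j)^2\leq C\bigl(1+A_U(L_j)\area_VE\bigr).$$
\end{lem}

\begin{proof}
Let $z_1,\dots,z_l$ be a net in $L_j\subset U$, so that $l\leq CA_U(L_j)$. Put $\lambda_i=\rho_V(z_i)/\rho_U(z_i)$. By (\ref{koebe}), $\rho_V/\rho_U\asymp\lambda_i$ on $B_U(z_i,2\eta)\subset B_V(z_i,2\eta)$. The disjoint disks $B_U(z_i,\eta/2)$ lie in $E$, hence
$$\sum\lambda_i^2\leq C\area_VE .$$

The disks $B_U(z_i,\eta)$ cover the connected set $L_j$, so their intersection graph has a spanning tree. Root it, and join each vertex to its parent by a path of $U$-length less than $2\eta$. We get a connected set $\Gamma$ containing the net, of $V$-length
$$|\Gamma|\leq C\sum\lambda_i\leq C\bigl(A_U(L_j)\area_VE\bigr)^{1/2}.$$
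The set $N_V(L_j)$ lies in the $2\eta$-neighborhood of $\Gamma$ in $V$. This neighborhood is covered by $C(1+|\Gamma|)$ disks of radius $3\eta$. Hence $A_V(L_j)\leq C(1+|\Gamma|)$.
\end{proof}

\subsection{Long chains}\label{sec long}
From now on, $s=\lceil6/\kappa\rceil+1$ and $d=d(s)$.

\begin{lem}\label{long}
Suppose that $n\geq2/\kappa$ and $p_L(n)\geq\kappa n$. Let $V$ be a recurrent piece of depth $n$. Then for every $j$ there is $t\geq3n$ such that the chain $U_{n+t-i}(j+i)$, $0\leq i\leq t$, ends at $V$ and has rank at most $s$.
\end{lem}

\begin{proof}
Call a time interval $[a,b]$ {\it simple} if $U_n(b)$ contains none of $L_a,\dots,L_{b-1}$. For such an interval, the pieces $U_{n+b-h}(h)$, $a\leq h\leq b$, are pairwise disjoint. Indeed, if those with indices $h<h'$ met, then $L_h\subset U_{n+b-h'}(h')$. Applying $f^{b-h'}$ would give $L_{b-(h'-h)}\subset U_n(b)$.

Starting from any time $a$, wait until the last of the $p_L(n)$ recurrent pieces is visited for the first time. This gives a simple interval of length at least $p_L(n)-1\geq\kappa n/2$. Starting from $j$, take $s-1$ such intervals in a row, and then wait for the first visit to $V$. We obtain an interval $[j,j+t]$ with $t\geq3n$ that is a union of $s$ simple ones. Over each of them, the terms of our chain lie in the disjoint pieces just described.
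\end{proof}

\subsection{Completion of the proof of the Complexity Bound}
In a piece of depth $n$, the size of an admissible continuum is at most the area of the $\eta$-neighborhood of $K_\infty$ in $D_n$. This is finite and independent of the continuum. So sizes at bounded depth are bounded.

Put $n_k=4^k\lceil2/\kappa\rceil$. We may assume that $n\geq n_0$, and we choose $l$ with $n\leq n_l<4n$. Lemma \ref{long} applies at the depths $n_0,\dots,n_l$.

We first select recurrent pieces $V_k$ of depth $n_k$, $k\leq l$, such that the chain of length $3n_k$ starting at $V_{k+1}$ ends at $V_k$ and has rank at most $s$. Take any recurrent $V_0$. Given $V_k$, apply Lemma \ref{long} for each $j$ and keep the last $3n_k$ steps of the resulting chain. These truncated chains start at arbitrarily late times, in finitely many pieces of depth $n_{k+1}$. So one of the starting pieces is recurrent, and we call it $V_{k+1}$.

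Let
$$a_k=\sup\{A_{V_k}(L_j):\ L_j\subset V_k\},\qquad c\leq a_k<\infty .$$
We claim that for $1\leq m\leq k\leq l$,
\begin{equation}\label{recursion}
a_k\leq C_1\bigl(4^{-m}a_{k-m}+m\bigr),
\end{equation}
where $C_1$ does not depend on $k$, $m$ or $L$.

Let $L_j\subset V_k$. Lemma \ref{long} gives a chain $U^0,\dots,U^t=V_k$ of rank at most $s$, with $L_j\subset U^0\subset V_k$ and $t\geq3n_k$. Put $E=N_{U^0}(L_j)$. By Lemma \ref{transform}, $f^t$ is at most $d$-to-one on $E$, and
\begin{equation}\label{one}
A_{U^0}(L_j)\leq d(a_k+sC_0)\leq Ca_k .
\end{equation}

The chain from $V_k$ to $V_{k-m}$ has length $\tau=n_k-n_{k-m}<t$ and rank at most $ms$. The map $f^\tau$ is at most $d$-to-one on $E\subset N_{V_k}(L_j)$. So Lemma \ref{transform}(ii) gives
\begin{equation}\label{two}
\area_{V_k}E\leq d\,\bigl(\area_{V_{k-m}}f^\tau(E)+msC_0\bigr).
\end{equation}

Next, $f^\tau(E)\subset N_{U^\tau}(L_{j+\tau})\subset N_{V_{k-m}}(L_{j+\tau})$. The further images of this set follow the chain $U^\tau,\dots,U^t$, which has rank at most $s$ and length $T=t-\tau\geq2n_k$. By Lemma \ref{images},
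\begin{equation}\label{three}
\area_{V_{k-m}}f^\tau(E)\leq C\bigl(4^{-m}a_{k-m}+1\bigr).
\end{equation}

Insert (\ref{one}), (\ref{two}) and (\ref{three}) into Lemma \ref{quadratic} for the pair $U^0\subset V_k$, and take the supremum over $j$:
$$a_k^2\leq C\bigl(1+a_k(4^{-m}a_{k-m}+m)\bigr).$$
Since $a_k\geq c$, this proves (\ref{recursion}).

Now fix $m$ with $C_14^{-m}\leq1/2$. The numbers $a_k$ with $k<m$ are sizes at bounded depth. So (\ref{recursion}) yields $a_k\leq C$ for all $k\leq l$. By Lemma \ref{long}, there is a chain of rank at most $s$ from a piece $U\supset L$ to $V_l$. By Lemma \ref{transform}, $A_U(L)\leq C$. Since $U\subset U_n(0)$, the bound follows from (\ref{diam}) and the Schwarz Lemma. \qed

\subsection{Complexity Bound: a Euclidean variation}

\begin{cor}\label{euclid}
For all $\kappa\in(0,1)$ and $\delta>0$ there is $N$ with the following property. If $L$ is admissible and $p_L(k)\geq\kappa k$ for all $k\leq N$, then $\diam L\leq\delta$. In particular, every non-degenerate admissible continuum satisfies
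$$\liminf_{n\to\infty}p_L(n)/n=0 .$$
\end{cor}

\begin{proof}
Suppose that there are counterexamples $L^\nu$ with $N\to\infty$. They have bounded hyperbolic diameter in pieces $U^\nu$ whose depths tend to infinity. Since $\diam L^\nu>\delta$, there is a point at bounded hyperbolic distance from $L^\nu$ where $\rho_{U^\nu}\leq C/\delta$. By (H2) of the Appendix, after passing to a subsequence, the $U^\nu$ contain a common disk. Its center is at bounded distance from $L^\nu$ in $U^\nu$.

Let $G$ be the component of the interior of $\bigcap D_n$ containing this disk. By (H3), $L^\nu\subset G$ for large $\nu$. All points of $G$ visit the same pieces. So a point $x$ of one such $L^\nu$ satisfies $p_x(k)\geq\kappa k$ for all $k$.

Let $G_j$ be the component of the interior of $\bigcap D_n$ containing $f^jx$. Then $f(G_j)\subset G_{j+1}$. The $G_j$ are pairwise disjoint, because $p_x$ is unbounded. So their inner radii tend to $0$, and $\inf\rho_{G_j}\to\infty$ by (H2).

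Fix $R>0$, and let $H_j$ be the closed hyperbolic disk of radius $R$ about $f^jx$ in $G_j$. Then $f(H_j)\subset H_{j+1}$ and $\diam H_j\to0$. Replace $K_0$ by a compact neighborhood of it in $D$, and choose $\eta$ as in (b) of \S\ref{sec pieces}. These choices do not depend on $R$. For large $j$, the continuum $H_j$ is admissible and has complexity $p_x$. By the Complexity Bound, its diameter in every piece containing it is at most a constant independent of $R$. By (H3), this diameter is at least $R/2$ in all deep pieces. This is a contradiction for large $R$.
\end{proof}

In the simple example of the Introduction, let $D$ consist of two slightly larger disks. A sequence that is not eventually periodic has more than $n$ words of length $n$ that occur infinitely often \cite{MH}. Hence $p_L(n)>n$, and $L$ is a point.

\section{The Shrinking Law}\label{sec law}

\subsection{Low complexity}
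For a compact invariant set $S\subset D$, let $p_S(n)$ be the number of pieces of depth $n$ meeting $S$.

\begin{lem}\label{plateau}
Suppose that for each $n$, the pieces of depth $n$ meeting $S$ are exactly the recurrent pieces of some orbit that is relatively compact in $D$. Suppose also that $\liminf p_S(n)/n=0$. Then for every $M\geq1$ there are arbitrarily large $n$ such that the pieces of depth $n$ meeting $S$, suitably numbered, satisfy (\ref{cyclic}) with $\OO=D$.
\end{lem}

\begin{proof}
There are arbitrarily large $n'$ with $p_S(2n')<n'/M$. Since $p_S$ is non-decreasing, there is $n\in[n',2n')$ with $p_S(n)=p_S(n+1)=q\leq n/M$. Each of the $q$ pieces of depth $n$ meeting $S$ contains exactly one such piece of depth $n+1$, and the latter is mapped into one of the $q$ pieces. This defines a self-map of the set of $q$ pieces.

The orbit given for depth $n+1$ eventually follows this self-map, and it visits all $q$ pieces infinitely often. So the self-map is a cyclic permutation. The second condition in (\ref{cyclic}) holds because $n\geq Mq$.
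\end{proof}

By Corollary \ref{euclid}, the lemma applies to $S=\omega(L)$ whenever $L$ is admissible and non-degenerate. Every point of $\omega(L)$ then visits all recurrent pieces of arbitrarily large depths infinitely often. Hence for such $L$,
\begin{equation}\label{same}
p_y=p_L\qquad\text{for all } y\in\omega(L).
\end{equation}

\begin{proof}[Proof of the Wandering Continuum Theorem]
The set $\omega(L)$ is mapped onto itself. It has arbitrarily small neighborhoods $D$ that are finite unions of disjoint Jordan disks. For large $j$, the continuum $L_j$ is admissible by (a) of \S\ref{sec pieces}, and it is non-degenerate. By Lemma \ref{plateau}, $\omega(L)$ is cyclic.
\end{proof}

\subsection{Minimal obstructions}
A continuum is {\it $\eps$-stable near $\La$} if it and all its forward images have diameter at most $\eps$ and lie in the closed $\eps$-neighborhood of $\La$. We call a compact invariant set $\La$ {\it obstructed} if for every $\eps>0$ some non-degenerate continuum is $\eps$-stable near it. (This is the failure of continuum-wise expansiveness, in the sense of Kato \cite{Ka}, on every neighborhood of $\La$.)

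\begin{thm}\label{reduction}
Every obstructed set contains an obstructed cyclic set.
\end{thm}

\begin{proof}
The intersection of a nested family of obstructed sets is obstructed. By Zorn's Lemma, there is a minimal obstructed subset $S$. We will show that it is cyclic.

Choose non-degenerate continua $L^\nu$ that are $1/\nu$-stable near $S$. Any Hausdorff limit of the sets $\omega(L^\nu)$ is an obstructed subset of $S$. So $\omega(L^\nu)\to S$, and in particular $f(S)=S$.

Let $D\Subset\Omega$ be a neighborhood of $S$. For fixed $n$ and large $\nu$, the recurrent pieces of $L^\nu$ of depth $n$ are exactly those that meet $S$. Thus $p_{L^\nu}\to p_S$ pointwise. By Lemma \ref{plateau}, it suffices to derive a contradiction from the assumption that $p_S(n)\geq\kappa n$ for some $\kappa\in(0,1)$ and all $n$.

Let $K_0\subset D$ be a compact neighborhood of $S$. Take $\eta$ and $\delta_0$ as in (b) of \S\ref{sec pieces}. Choose $r\leq\delta_0/2$ so that $K_0$ contains the closed $2r$-neighborhood of $S$. For $\nu>1/r$, pick $x\in L^\nu$ and let $T$ be the closure of its orbit. Call a continuum $H$ {\it confined} if it contains a point $y\in T$ such that
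$$f^j(H)\subset\overline B(f^jy,r)\qquad\text{for all } j\geq0 .$$
Forward images of confined continua are confined. A confined continuum is admissible, and by (\ref{same}) it has complexity $p_{L^\nu}$. So for large $\nu$, Corollary \ref{euclid} gives
\begin{equation}\label{half}
\diam H\leq r/2\qquad\text{for every confined } H .
\end{equation}

For large $\nu$, no confined continuum contains a critical point. Otherwise one of the finitely many critical points in $K_0$ would have complexity $p_{L^\nu}$ for infinitely many $\nu$. These functions would then all be equal to $p_S$, and the corresponding $L^\nu$ would be points by Corollary \ref{euclid}. We now fix such a large $\nu$.

For $y\in T$, let $P_k(y)$ be the component containing $y$ of
$$\{z:\ |f^jz-f^jy|<r\ \text{ for } 0\leq j\leq k\}.$$
It is simply connected by the Maximum Principle. Any Hausdorff limit of closures of such domains with $k\to\infty$ is confined. So there is $n$ such that for all $k\geq n$ and $y\in T$, the closure of $P_k(y)$ lies in $B(y,r)$ and contains no critical points. Hence for $k\geq n$ the map $f\colon P_{k+1}(y)\to P_k(fy)$ is proper and unbranched, so it is a conformal isomorphism.

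The set $H=\bigcap_k\overline{P_k(x)}$ is a confined continuum containing $L^\nu$. By (\ref{half}), $H\subset P_k(x)$ for all $k$. By (\ref{half}) and uniform continuity, there is $\sigma>0$ such that $P_n(f^jx)$ contains the $\sigma$-neighborhood of $f^j(H)$ for every $j$. Therefore the hyperbolic diameter of $f^j(H)$ in $P_n(f^jx)$ is bounded independently of $j$. It equals the diameter of $H$ in $P_{n+j}(x)$.

Since $H$ is not a point, the Koebe Theorem shows that all the domains $P_k(x)$ contain a fixed neighborhood of $H$. This contradicts the definition of $H$.
\end{proof}

\subsection{Completion of the proof of the Shrinking Law}
The passage from continua to pullbacks is a standard compactness argument.

\begin{lem}\label{pullbacks}
Let $\La$ be a compact invariant set and $\eps>0$. Suppose that every continuum $L$ meeting $\La$ with $\sup_{j\geq0}\diam f^j(L)\leq\eps$ is a point. Then pullbacks shrink along $\La$. The same holds for a rational map, in the spherical metric.
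\end{lem}

\begin{proof}
We may assume that the closed $\eps$-neighborhood of $\La$ lies in $\Omega$. By compactness, for every $\gamma>0$ there is $N(\gamma)$ with the following property. If a continuum meets $\La$ and its images of orders $0,\dots,N(\gamma)$ have diameter at most $\eps$, then its diameter is at most $\gamma$.

Choose $\gamma$ so that for $x\in\La$, the component of $f^{-1}(\overline B(fx,\gamma))$ containing $x$ has diameter at most $\eps$. Then choose $r$ so that pullbacks of $r$-disks of order at most $N(\gamma)$ have diameter at most $\eps$.

Suppose this bound holds up to order $n\geq N(\gamma)$. Then pullbacks of order $n$ have diameter at most $\gamma$, so the bound holds for order $n+1$. Thus it holds for all orders. Consequently, for any $\gamma'>0$, pullbacks of order at least $N(\gamma')$ have diameter at most $\gamma'$.
\end{proof}

Under the assumptions of the Shrinking Law, the only cyclic subsets of $\La$ are repelling cycles. They are not obstructed. By Theorem \ref{reduction}, $\La$ is not obstructed, and Lemma \ref{pullbacks} applies. \qed

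\section{Puzzles, minimal sets and rational maps}\label{sec appl}

\subsection{Proof of the Puzzle Theorem}
Suppose that $\La$ satisfies the three conditions. By Theorem \ref{reduction}, there is $\eps>0$ such that only points are $\eps$-stable near $\La$. Cover $\La$ by finitely many Jordan disks of diameter at most $\eps$, with disjoint closures in $\Omega$, each meeting $\La$. Let $D$ be their union.

The pieces are simply connected, since $f$ maps fills into fills. Any Hausdorff limit of closures of pieces of growing depth is $\eps$-stable near $\La$. So the diameters of the pieces tend to $0$. From some depth $n_0$ on, the pieces meeting $\La$ are compactly contained in $D$. Hence they are mapped properly onto pieces of depth one less. Let $\VV_n$ be the union of the pieces of depth $n_0+n$ meeting $\La$.

Conversely, suppose that $\La$ has a puzzle. Then it is totally disconnected. It contains no superattracting cycle, since the disks around such a cycle could not shrink. Around any other cycle, deep disks contain no critical points. An inverse branch then maps one of them compactly into itself, so the cycle is repelling.

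It remains to show that every cyclic set $S\subset\La$ is finite. Let $p(n)$ be the number of components of $\VV_n$ meeting $S$. Choose $n_0$ so that all critical points in these components of $\VV_{n_0}$ belong to $S$. Apply (\ref{cyclic}) with $\OO=\VV_{n_0}$ and $M=1$. By properness, each $W_i$ lies in a component of $\VV_{n_0+q}$. So $p(n_0+q)\leq q$, and hence $p(n)=p(n+1)$ for some $n\geq n_0$.

Let $U$ be a component of $\VV_{n+1}$ meeting $S$. The disk $f(U)$ contains just one component $U'$ of $\VV_{n+1}$ meeting $S$, and $U'$ contains all critical values of $f|U$. So $U\cap f^{-1}(U')$ is connected. It contains $S\cap U$, which gives $p(n+2)=p(n+1)$. By induction $p$ is bounded, so $S$ is finite. \qed

\subsection{Proof of the Minimal Set Theorem}
Let $\La$ be a minimal set that is not cyclic. It has no cyclic subsets, so pullbacks of $r$-disks shrink along $\La$ for some $r>0$. It is infinite, so it has no isolated points. By the Puzzle Theorem, it suffices to show that $\La$ is totally disconnected. We use an argument of Ma\~n\'e \cite{M1}.

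Suppose that $\La$ contains a non-degenerate continuum. By shrinking, some forward image $H$ of it has diameter at least $r$. There is also $N$ such that $f^N$ maps every continuum in $\La$ of diameter at least $r/4$ to one of diameter at least $r$. The set $\La$ is a finite disjoint union of minimal sets of $f^N$, and $H$ lies in one of them, $\La_0$. Let $B$ be an open disk of radius $r/8$ centered on $\La_0$.

Every continuum of diameter at least $r$ contains a subcontinuum of diameter at least $r/4$ that misses $B$. Starting from $H$, alternately pass to such a subcontinuum and apply $f^N$. By compactness, we find a point of $\La_0$ whose $f^N$-orbit misses $B$. This contradicts minimality. \qed

\subsection{Rational maps: shrinking}
Let $f$ and $\La$ be as in the Shrinking Law for rational maps. The sphere is a periodic continuum, so we may assume that $\infty\notin\La$. By Theorem \ref{reduction}, there is $\eps_0>0$ such that only points are $\eps_0$-stable near $\La$. (If $\La$ is empty, this is vacuous.) Let $J'$ be the set of points of $J$ at distance at least $\eps_0/2$ from $\La$. By Ma\~n\'e's Theorem and compactness, there is $\eps<\eps_0/2$ such that pullbacks of closed $\eps$-disks centered on $J'$ shrink uniformly.

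Let $L$ be a continuum through a point $x\in J$, with $\diam f^j(L)\leq\eps$ for all $j$. If the orbit of $x$ visits $J'$ infinitely often, then $L$ is a point by the choice of $\eps$. Otherwise, some image of $L$ is $\eps_0$-stable near $\La$, and again $L$ is a point. By Lemma \ref{pullbacks}, there is $r>0$ such that the components of $f^{-n}(B(x,r))$, $x\in J$, shrink uniformly.

\subsection{Rational maps: local connectivity}
Let $J$ be connected and different from the sphere. All Fatou components are simply connected. By Sullivan's Theorem and the absence of indifferent cycles, each of them is eventually mapped to an attracting basin. Passing to an iterate, we may assume that the periodic components are fixed. We will verify Whyburn's Criterion.

Let $G$ be a fixed component, and let $e$ be the degree of $f|G$. Take a hyperbolic disk $G^0\Subset G$, centered at the attracting point, that contains the closure of the part of the postcritical set lying in $G$. Its preimages $G^k$ under the iterates of $f|G$ are Jordan disks exhausting $G$, and $G^k\Subset G^{k+1}$. Parametrize the annulus $\overline{G^1}\sm G^0$ smoothly and compatibly with $f$ on the boundary. Lifting this parametrization, we get a homeomorphism
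$$\Psi\colon\T\times[0,\infty)\to G\sm G^0,\qquad f(\Psi(\theta,t+1))=\Psi(e\theta,t).$$
We call $\Psi(\theta,\cdot)$ a {\it ray} and $t$ the {\it level}. By the Schwarz Lemma, ray segments spanning one level have bounded hyperbolic length in $G$. So their spherical diameters tend to $0$ as the level grows.

Choose $N$ so that pullbacks of order $N$ of $r$-disks centered on $J$ have diameter less than $r/4$. Choose $k_0$ so that beyond level $k_0$ the rays stay within $r/4$ of $J$, and segments spanning at most $N$ levels have diameter less than $r/4$.

We claim that every ray segment beyond level $k_0$ has diameter less than $r/2$, and hence lies in an $r$-disk centered on $J$. We use induction on the number of levels it spans. Remove the first $N$ levels. The remainder is mapped by $f^N$ to a shorter segment beyond level $k_0$, so it has diameter less than $r/4$. The claim follows.

Consequently, ray segments beyond level $k_0+k$ lie in pullbacks of order $k$. So $\Psi(\cdot,t)$ converges uniformly to a map of $\T$ onto $\di G$, and $\di G$ is locally connected.

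Now let $G'$ be any other Fatou component, and let $n$ be the first moment when $f^n(G')$ is a fixed component $G$. The map $f^n\colon G'\to G$ is unbranched over $G\sm G^0$. Its degree is bounded, since each critical point is passed at most once. The rays lift to $G'$, and their segments beyond level $k_0+k$ lie in pullbacks of order $n+k$. So $\di G'$ is locally connected, and the lifted tails beyond level $k_0$ are uniformly small for large $n$.

The rest of $G'$ is the preimage of $\overline{G^{k_0}}$. This is a closed disk whose complement in $G'$ is an annulus of modulus bounded below. So its hyperbolic diameter is bounded. The components are disjoint, so their inner radii tend to $0$, and hence so do the spherical diameters of these disks. Each $n$ accounts for finitely many components. Thus only finitely many Fatou components have diameter greater than any given positive number. \qed

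\section{Appendix: Hyperbolic metric and plane topology}

\subsection{Hyperbolic metric}
We use curvature $-1$, so that $\Delta\log\rho_U=\rho_U^2$. Besides the Schwarz Lemma and the Koebe Theorem (see \cite{A}), we need three standard facts.

\smallskip\noindent (H1)
For a finite set $Q\subset\C$ with $|Q|\geq2$, the area of $\C\sm Q$ is $2\pi(|Q|-1)$.

\smallskip\noindent (H2)
The metric of $\C\sm\{0,1\}$ is complete. Its density is bounded below on bounded sets and tends to $\infty$ at $0$ and $1$. Hence for domains $U$ in a fixed bounded set, $\rho_U(z)\to\infty$ uniformly as $\dist(z,\di U)\to0$.

\smallskip\noindent (H3)
Let $U_1\supset U_2\supset\dots$ be bounded domains, and let $G$ be a component of the interior of $\bigcap U_n$. Then $\rho_{U_n}\to\rho_G$ locally uniformly in $G$. In particular, for $x\in G$, $R>0$ and large $n$, the distance in $U_n$ from $x$ to the complement of $B_G(x,R)$ is at least $R/2$.

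\smallskip
To see (H3), take a limit of universal coverings of the $U_n$ centered at $x$. It is non-constant, so by Hurwitz's Theorem it takes values in $G$. This gives $\lim\rho_{U_n}(x)\geq\rho_G(x)$. The opposite inequality is the Schwarz Lemma, and uniformity follows from Dini's Theorem.

\subsection{Fills and injectivity}
The {\it fill} of a bounded domain is its union with the interiors of all Jordan curves in it. This is the smallest simply connected domain containing it. By the Argument Principle, a map that is holomorphic on the fill takes it into the fill of the image.

\begin{lem}\label{valence}
For an open set $D\Subset\Omega$ there are a finite set $\Sigma$ and a number $d_0$ with the following properties. The map $f|D$ is at most $d_0$-to-one. It is injective on every subdomain of $D$ that it maps into a simply connected domain disjoint from $\Sigma$.
\end{lem}

\begin{proof}
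Let $\chi$ be a smooth function with compact support in $\Omega$, equal to $1$ near $\overline D$ and locally constant near the critical points of $f$. By Runge's Theorem, there is a rational function $g$ arbitrarily close to $f$ near the support of $\chi$. Put $F=g+\chi(f-g)$.

Off the support of $d\chi$, the map $F$ is meromorphic. On that support it is $C^1$-close to $f$, so it is an orientation preserving local diffeomorphism. Hence $F$ is a branched covering of the sphere that extends $f|D$. Let $d_0$ be its degree and $\Sigma$ its set of critical values.
\end{proof}

\subsection{Three classical theorems}
\mbox{}

\smallskip\noindent{\bf Ma\~n\'e's Theorem} \cite{M2}.
Let $f$ be a rational map. Let $x\in J$ be neither a parabolic periodic point nor a point of the limit set of a recurrent critical point. Then $x$ has a neighborhood $U$ such that the maximal diameter of the components of $f^{-n}(U)$ tends to $0$.

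\smallskip\noindent{\bf Sullivan's Theorem} \cite{S}.
Every Fatou component of a rational map is eventually periodic.

\smallskip\noindent{\bf Whyburn's Criterion} \cite{W}.
A continuum in the sphere is locally connected if its complementary components have locally connected boundaries and, for each $\delta>0$, only finitely many of them have diameter greater than $\delta$.

\end{document}
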